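\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ML}{\mathbf{ML}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\ov}{\overline}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Pm}[2]{{}_{#1}\mathrm{P}^m_{#2}}

\title{The motivic fundamental group of an arbitrary hyperbolic curve}
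\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the motivic fundamental group of any hyperbolic curve, affine or projective, at any ordinary or tangential basepoint, generates a Tannakian category which contains the cohomology of all finite étale covers of the moduli spaces $\cM_{0,n}$ and the unipotent fundamental groupoids of all smooth varieties over $\Qb$. In particular, it contains the motives of all abelian varieties and all mixed Tate motives over number fields. In genus at least two, the category generated by the unipotent quotient alone contains all mixed Tate motives over $\Z$. The proof rests on a fixed point theorem for algebraic completions of free groups, from which we derive a motivic counterpart of the injectivity theorem of M.~Matsumoto, Y.~Hoshi and S.~Mochizuki for configuration spaces.
\end{abstract}

\maketitle
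\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed subfield of $\CC$ and $X$ a smooth connected curve over $k$. Two questions go back to P.~Deligne \cite{De}: is the fundamental group of $X$ a motive, and which motives does it contain? For the unipotent completion, the first question was treated by Deligne and A.~B.~Goncharov \cite{DG}. S.~Tur-Dorvault \cite{TD} then constructed a motivic path space $\Pm{\bx}{\by}W$ for every smooth variety $W$ and all ordinary or tangential basepoints $\bx,\by$. This article is about the second question.

We work in Nori's Tannakian category of mixed motives over $k$, whose group is denoted by $G$. There $\HH^0(\Pm{\bx}{\by}W)$ is defined unconditionally, and it is the algebra of functions on the unipotent torsor of paths. We write $\Pi(X,\bx)$ for the \textbf{motivic fundamental group} of $X$, that is, the completion of $\pi_1(X(\CC),\bx)$ with respect to all motivic local systems. It carries an action of $G$, so that $\cO(\Pi(X,\bx))$ is an ind-motive. Its largest unipotent quotient is $\pi_1^\un(X,\bx)$.

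\begin{thm}[Theorems \ref{hurwitz} and \ref{paths}, Corollary \ref{examples}]\label{main}
Let $X$ be any hyperbolic curve over $k$, and $\bx$ an ordinary or tangential basepoint. The Tannakian category generated by $\cO(\Pi(X,\bx))$ contains:
\begin{itemize}
\item the motives $\HH^i(Z)$, for all $i$ and all finite étale covers $Z$ of all $\cM_{0,n}$, $n\geq4$;
\item the motives $\HH^0(\Pm{\mathbf a}{\mathbf b}W)$, for all smooth connected varieties $W$ over $\Qb$ and all ordinary or tangential basepoints $\mathbf a,\mathbf b$ defined over $\Qb$;
\item in particular, all motives of abelian varieties, all $1$-motives and all mixed Tate motives over number fields.
\end{itemize}
More precisely, an element of $G$ which acts on $\Pi(X,\bx)$ by an inner automorphism acts trivially on all these motives.
\end{thm}

The same method applies to the unipotent quotient. It extends the theorem of F.~Brown \cite{Br} to curves of higher genus.

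\begin{thm}[Subsection \ref{unip}]\label{mainun}
Let $X$ be a smooth connected curve of genus at least two over $k$, affine or projective, and $x\in X(k)$. The Tannakian category generated by $\HH^0(\Pm xxX)$ contains all mixed Tate motives over $\Z$. Consequently:
\begin{itemize}
\item the Mumford--Tate group of $\pi_1^\un(X,x)$ surjects onto the group of mixed Tate motives over $\Z$;
\item if $k=\Qb$, every multiple zeta value lies in the field generated over $\Qb$ by the periods of $\pi_1^\un(X,x)$, which are iterated integrals along loops in $X$.
\end{itemize}
\end{thm}

\begin{rem}
We do not prove that $G$ acts faithfully on $\Pi(X,\bx)$ for every $X$. By Theorem \ref{main}, this would follow for $k=\Qb$ if the covers of the $\cM_{0,n}$ generated all motives. We do not know whether they do.
\end{rem}

\subsection{The case of the projective line minus three points}

For $\cM_{0,4}=\mathbb P^1\setminus\{0,1,\infty\}$ much is known. Brown \cite{Br} proved that its unipotent fundamental groupoid generates the mixed Tate motives over $\Z$. A.~Petrov \cite{Pe} found every semisimple Galois representation of geometric origin among the subquotients of the functions on its pro-algebraic fundamental group. J.~Ayoub \cite{Ay} proved that the motivic Galois group of $\Q$ acts faithfully on its motivic fundamental group.

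The last two results come from Belyi's theorem \cite{Be}: an open subset of any curve over $\Qb$ is an étale cover of $\cM_{0,4}$, so its fundamental group is a subgroup of finite index.

\subsection{The case of an arbitrary curve}

To repeat this argument on another curve $X$, one needs étale covers of $X$ which dominate all curves over $\Qb$. Their existence is a problem of F.~Bogomolov and Yu.~Tschinkel \cite{BT}; see \cite{BR} for recent work on such universal curves and on results of Petrov's type. For an arbitrary curve no such covers are known.

For the \emph{profinite} fundamental group there is another route. Matsumoto \cite{Ma} for affine curves, and Hoshi and Mochizuki \cite{HM} for projective curves, proved that the outer Galois action is faithful. They show that the action on $\pi_1(X)$ determines the action on the fundamental groups of the configuration spaces $X_n$. They then find $\cM_{0,4}$ at infinity, where three points collide.

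We follow this route, but the profinite theorem gives no information here. Since $k$ is algebraically closed, $G$ acts trivially on the finite quotients of $\Pi(X,x)$. All the motives of Theorem \ref{main} have to be found in its identity component.

\subsection{Content of the paper}

Our replacement for the profinite theorem is the following statement.

\begin{thm}[Theorem \ref{cusp}]
Suppose that $X$ has genus at least two. If $\sigma\in G$ acts on $\Pi(X)$ by an inner automorphism, then it acts on $\Pi(X_n)$ by an inner automorphism for every $n$.
\end{thm}

Let $\alpha,\beta$ be disjoint simple loops on $X$. Moving one point along $\alpha$ commutes with moving a second point along $\beta$. The resulting group $\Z^2$ acts on the tree obtained by cutting the punctured surface along $\alpha$, and it fixes exactly one vertex. We show that this remains true for the algebraic completion of the tree, even after applying $\sigma$ to $\Z^2$. The reason is that $\Z^2$ moves two coordinates on the space of edges by independent translations. This pins down the images of $\alpha$ and $\beta$ under $\sigma$.

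Section \ref{ml} collects what we need about motivic local systems. The fixed point theorem is proved in Section \ref{groups}, which is pure group theory, and it is applied to configuration spaces in Section \ref{conf}. In Section \ref{diag} we specialize to the tangential basepoints along the small diagonal and deduce the main theorems.

\subsection{Remarks and relations with other works}

The passage through configuration spaces is taken from the profinite and pro-$\ell$ theory \cite{IK,Ma,HM,Ta}. In particular, Theorem \ref{mainun} has an $\ell$-adic ancestor in the work of N.~Takao \cite{Ta} on Oda's conjecture, and his Lie-theoretic method should give another proof of it. That method uses the lower central series, which does not see the non-unipotent local systems needed for Theorem \ref{main}.

The extension argument in Proposition \ref{fiber} is a fiberwise form of arguments of M.~D'Addezio and H.~Esnault \cite{DE} and of E.~Jacobsen \cite{Ja}. Proposition \ref{tree}(2) adapts the criterion for affine quotients of \cite{CPS}. The assertion on mixed Tate motives in Theorem \ref{main} uses the theorem of A.~Kupers, D.~Rudenko and I.~Sierra \cite{KRS}.

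\subsection*{Notations and conventions}

Varieties are quasi-projective, and motives over subfields of $k$ are viewed over $k$. The genus of a curve is that of its compactification. Tannakian subcategories are stable under subquotients. An ind-motive belongs to such a subcategory if all its subobjects of finite rank do.

We fix an algebraically closed field $\Omega\supset\Q$ whose cardinality exceeds the dimensions of all the coordinate rings below. The Nullstellensatz then holds for these rings over $\Omega$. An \emph{element} of an affine group scheme is an $\Omega$-point. Quotient homomorphisms are surjective on elements. A motive $M'$ belongs to the category generated by $M$ if and only if every $\sigma\in G$ acting trivially on $M$ acts trivially on $M'$.

A bar denotes a Zariski closure and a hat a profinite completion. We use the following classical facts, for which see \cite{An}. The profinite completion of the fundamental group of a hyperbolic curve has trivial center. Profinite completion preserves short exact sequences whose kernel is such a fundamental group. Hence $\widehat{\pi_1}(\cM_{0,n})$ has trivial center.

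\section{Motivic local systems}\label{ml}

We first recall the formalism, including path spaces and tangential basepoints. We then express the property of acting by an inner automorphism in a form which does not involve a basepoint, and we describe its effect on cohomology.

\subsection{Recollections}

We use the following three facts.
\begin{enumerate}
\item[(M1)] Nori motives over $k$-varieties have the six operations and an ordinary $t$-structure. Their Betti realization is conservative and $t$-exact, and it commutes with the operations. Voevodsky motives admit a compatible realization in Nori motives. For $S$ smooth and connected, the objects of the heart with locally constant realization form a neutral Tannakian category $\ML(S)$ of \textbf{motivic local systems} \cite{IM,Te,Tu}.
\item[(M2)] Let $G(S,s)$ be the group of $\ML(S)$ at $s\in S(\CC)$. The homomorphism $G(S,s)\to G$ given by the constant objects is surjective. Its kernel $\Pi(S,s)$ is the Zariski closure of the image of $\pi_1(S(\CC),s)$ \cite{Ja,JT}.
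\item[(M3)] Over a dense open subset, a motivic local system is a subquotient of a Tate twist of the relative cohomology of a family. Hence its monodromy preserves a lattice, and its local monodromy is quasi-unipotent by the monodromy theorem.
\end{enumerate}

A \textbf{class} on $S$ is a Tannakian subcategory $\cT\subset\ML(S)$ containing the constant objects. We write $G_\cT$ for its group and $\Pi_\cT$ for the kernel of $G_\cT\to G$. A $k$-point of $S$ splits this homomorphism. Therefore
\begin{equation}\label{cofree}
\cO(G_\cT)\text{ is a direct sum of copies of }\cO(\Pi_\cT)\text{ as a representation of }\Pi_\cT .
\end{equation}
In particular, every finite-dimensional representation of $\Pi_\cT$ embeds in an object of $\cT$. The \textbf{unipotent class} consists of the motivic local systems with unipotent monodromy.

\subsection{Path spaces and tangential basepoints}\label{pathsub}

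Let $s\in S(k)$. Letting the endpoint $y$ vary in the cosimplicial path space gives an ind-object $\mathcal P_s$ of $\ML(S)$ with fibers $\HH^0(\Pm syS)$. By Beilinson's theorem \cite[Section 3]{DG}, its realization is the regular representation $\cO(\pi_1^\un(S,s))$. Thus every unipotent representation of $\pi_1(S(\CC),s)$ extends to $\Pi(S,s)$. So does every finite one, by Riemann's existence theorem.

Evaluation at the constant path is a morphism of motives $\epsilon:(\mathcal P_s)_s\to\Q$. View $G$ inside $G(S,s)$ by means of $s$. For $\sigma\in G$ and $\gamma\in\Pi(S,s)$ we get
\[
(\sigma f)(\gamma)=\epsilon(\gamma\sigma f)=\epsilon(\sigma^{-1}\gamma\sigma f)=f(\sigma^{-1}\gamma\sigma).
\]
So the action of $G$ on $\HH^0(\Pm ssS)$ is the one induced by its action on $\Pi(S,s)$.

\begin{lem}\label{spec}
Let $t:\mathcal S\to\mathbb A^1$ be smooth, with $\mathcal S$ and $S_0=t^{-1}(0)$ connected. There is an exact tensor functor
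\[
\Psi:\ML(\mathcal S\setminus S_0)\to\ML(S_0)
\]
which is the identity on constant objects. Its realization is restriction to a nearby fiber $t^{-1}(\varepsilon)$, with $\varepsilon>0$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the algebra $\cO(G(\Gm,1)/G)$, an ind-object of $\ML(\Gm)$. By (M3) and the remarks above, its realization is the algebra of matrix coefficients of all quasi-unipotent representations of $\Z$. For such a representation $V$, evaluation at $0$ is an isomorphism $(V\otimes\mathcal K)^\Z\to V$.

Let $i$ and $j$ be the inclusions of $S_0$ and of its complement, and put $\Psi(L)=\mathcal H^0i^*j_*(L\otimes t^*\mathcal K)$. This is a lax tensor functor. Its realization takes invariants under local monodromy in $L\otimes t^*\mathcal K$, so it is as stated by (M3). The other assertions can be checked after realization.
\end{proof}

Suppose that $\bx$ is a tangential basepoint of a curve $X$ and that $t$ is a local parameter with $dt(\bx)=1$. The lemma gives the fiber at $\bx$ as a functor to motives over $k$. This defines a section of $G(X,\bx)\to G$, hence the action of $G$ on $\Pi(X,\bx)$.

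\subsection{Flat lifts}

\begin{defi}
Let $\cT$ be a class on $S$. A \textbf{flat lift} of $\sigma\in G$ to $\cT$ is an element $\tau\in G_\cT$ above $\sigma$ which centralizes $\Pi_\cT$.
\end{defi}

A flat lift is the same as a family of automorphisms of the local systems $L\otimes\Omega$, for $L\in\cT$, which is natural, compatible with tensor products, and equal to $\sigma$ on constant objects. The notion is therefore independent of the basepoint. For any ordinary or tangential basepoint, a flat lift exists if and only if $\sigma$ acts on $\Pi_\cT$ by an inner automorphism.

\begin{lem}\label{covers}
Suppose that $\widehat{\pi_1}(S)$ has trivial center and that $\cT$ contains $f_*\Q$ for every finite étale $f:S'\to S$. Let $\tau$ be a flat lift of $\sigma$ to $\cT$. Then $\tau$ acts trivially on each $f_*\Q$. Moreover, if $S'$ is connected, $\sigma$ has a flat lift to any class $\cT'$ on $S'$ with $f_*\cT'\subset\cT$.
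\end{lem}

\begin{proof}
The action on the algebras $f_*\Q$ defines a homomorphism $G_\cT\to\widehat{\pi_1}(S)$. The image of $\tau$ is central, hence trivial. For $L\in\cT'$, the action of $\tau$ on $f_*L$ is then linear over $f_*\Q$, so it comes from an automorphism of $L\otimes\Omega$. These automorphisms form a flat lift.
\end{proof}

\begin{lem}\label{coh}
Suppose that $S(\CC)$ is aspherical and that $\HH^i(\pi_1(S(\CC)),\cO(\Pi_\cT))=0$ for $i>0$. Let $\tau$ be a flat lift of $\sigma$ to $\cT$. For $L\in\cT$, the action of $\sigma$ on the motive $\HH^i(S,L)$ is the one induced by the automorphism $\tau$ of $L\otimes\Omega$.
\end{lem}

\begin{proof}
For $i=0$, the motive $\HH^0(S,L)$ is a constant subobject of $L$. Let $i>0$. By \eqref{cofree}, the ind-object $L\otimes\cO(G_\cT)$ has no higher cohomology. Hence there is an inclusion $L\subset L'$ in $\cT$ which induces zero on $\HH^i$. The boundary map $\HH^{i-1}(S,L'/L)\to\HH^i(S,L)$ is then surjective. It commutes with both actions, and we conclude by induction.
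\end{proof}

\section{A fixed point theorem for completions of free groups}\label{groups}

We now study algebraic completions of groups acting on trees. The completed set of vertices is described by an algebra of functions. We find fixed vertices by first constructing invariant linear forms on this algebra.

\subsection{Saturated completions}

\begin{defi}
A \textbf{completion} of a finitely generated group $\pi$ is an affine group scheme $\ov\pi$ over $\Q$, with a Zariski dense homomorphism $\pi\to\ov\pi(\Q)$, such that $\pi$ preserves a lattice in every finite-dimensional representation of $\ov\pi$. It is \textbf{saturated} if $\HH^1(\pi,\cO(\ov\pi))=0$.
\end{defi}

Every representation $M$ of $\ov\pi$ embeds in a sum of copies of the injective representation $\cO(\ov\pi)$. It follows that $\ov\pi$ is saturated if and only if every class in every $\HH^1(\pi,M)$ dies in a larger representation of $\ov\pi$. In that case $\HH^1(\ov\pi,M)=\HH^1(\pi,M)$. The representations of $\ov\pi$ are then stable under extension among those of $\pi$, and in particular they include all unipotent representations.

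\begin{lem}\label{obs}
Let $\ov\pi$ be a completion and $P\subset\pi$ a subgroup. Every finite-dimensional representation of $\ov P$ is a quotient, and also a subrepresentation, of a representation of $\ov\pi$.
\end{lem}

\begin{proof}
Such a representation is a quotient of a $P$-stable subspace $W$ of a representation of $\ov\pi$. Put $d=\dim W$. Since $P$ preserves a lattice in $W$, it acts on $\Lambda^dW$ by signs. Hence $W^\vee\simeq\Lambda^{d-1}W\otimes\Lambda^dW$ embeds in a representation of $\ov\pi$, and $W$ is a quotient of one. The second assertion follows by duality.
\end{proof}

\begin{lem}\label{shift}
Let $\theta$ be a locally finite automorphism of a commutative $\Omega$-algebra $R$. If $\theta h=h+1$ for some $h\in R$, then $\theta-1$ is surjective on $R$.
\end{lem}

\begin{proof}
It suffices to treat the generalized eigenspace for the eigenvalue $1$. This is a subalgebra containing $h$. On it, $D=\log\theta$ is a locally nilpotent derivation with $Dh=1$, and
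\[
f=D\sum_{j\geq0}\frac{(-1)^j}{(j+1)!}\,h^{j+1}D^jf .
\]
Finally, $\theta-1$ is the product of $D$ and an invertible operator commuting with $D$.
\end{proof}

For example, let $c\in\ov\pi$ have nontrivial image in a unipotent algebraic quotient $U$. The quotient map from $U$ to the cosets of the one-parameter subgroup through $c$ is a trivial $\Ga$-torsor. So there is a function $h$ with $h(uc)=h(u)+1$, and
\begin{equation}\label{cyclic}
\HH^1(\langle c\rangle,\cO(\ov\pi))=0\qquad\text{for such }c\in\pi .
\end{equation}

\subsection{The vertices of the completed tree}

In the rest of this section $\cO$ denotes the coordinate ring over $\Omega$ of the completion under consideration. Invariants and cohomology are taken for right translations.

\begin{prop}\label{tree}
Let $\pi$ be a free group of finite rank or a closed orientable surface group, and $\ov\pi$ a saturated completion. Write $\pi$ as the fundamental group of a finite graph of groups whose edge groups are trivial or infinite cyclic. Let $P$ be a vertex group which is free of finite rank.
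\begin{enumerate}
\item We have $\HH^1(P,\cO)=0$, and $\ov P$ is a saturated completion of $P$.
\item Evaluation identifies the set of cosets $\ov\pi/\ov P$ with the set of algebra homomorphisms $\cO^P\to\Omega$.
\item Let $h:\ov\pi\to\Ga$ be a homomorphism vanishing on the edge groups, and let $\gamma\in\ov\pi$ satisfy $h(\gamma)\neq0$. Then $\gamma$ fixes at most one coset. If $\gamma\in\ov P$, then $\ov P$ is its own normalizer.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_v$ and $C_e$ be the vertex and edge groups. Since $\pi$ is residually torsion-free nilpotent, \eqref{cyclic} gives $\HH^1(C_e,\cO)=0$. We also have $\HH^1(\pi,\cO)=0$. The Mayer--Vietoris sequence thus gives $\HH^1(P,\cO)=0$ and an exact sequence
\begin{equation}\label{mv}
0\to\Omega\to\bigoplus_v\cO^{P_v}\to\bigoplus_e\cO^{C_e}\to0 ,
\end{equation}
which is compatible with left translations. As $P$ is free, $\HH^1(P,-)$ is right exact. So it vanishes on the quotient $\cO(\ov P)\otimes\Omega$ of $\cO$, which proves (1).

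Let $\mathcal F$ be an $\cO$-module with a compatible algebraic action of $\ov P$. By Lemma \ref{obs}, it is a quotient of a sum of modules $\cO\otimes V\simeq\cO^{\dim V}$, with $V$ a representation of $\ov\pi$. Hence $\HH^1(P,\mathcal F)=0$, and taking invariants is exact on such modules.

Two distinct cosets have comaximal ideals $J,J'$. The invariant element $(0,1)$ of $\cO/J\times\cO/J'$ lifts to $\cO^P$, so $\cO^P$ separates the cosets. Conversely, let $\mathfrak m$ be the kernel of a homomorphism $\cO^P\to\Omega$. If $\mathfrak m\cO=\cO$, then finitely many elements of $\mathfrak m$ define a surjection $\cO^r\to\cO$. Taking invariants gives $\mathfrak m=\cO^P$, which is absurd. So $\mathfrak m$ vanishes at some element of $\ov\pi$. This proves (2).

Under the hypothesis of (3), $h$ belongs to each $\cO^{C_e}$. By Lemma \ref{shift}, left translation by $\gamma$ minus the identity is surjective on $\bigoplus_e\cO^{C_e}$. By \eqref{mv}, it is also surjective on $\cO^P/\Omega$, which is a quotient of this sum. The difference of the evaluations at two fixed cosets is a $\gamma$-invariant linear form on $\cO^P/\Omega$, so it is zero. The cosets coincide by (2). Finally, if $g$ normalizes $\ov P$, then every element of $\ov P$ fixes both $\ov P$ and $g\ov P$.
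\end{proof}

\begin{cor}\label{center}
Let $\ov F$ be a saturated completion of a free group, and $e_1,e_2$ two distinct members of a basis. An element of $\ov F$ which commutes with $e_1$ and $e_2$ is trivial.
\end{cor}

\begin{proof}
By Proposition \ref{tree}(3), this element lies in $\ov{\langle e_1\rangle}\cap\ov{\langle e_2\rangle}$. By Proposition \ref{tree}(1) we have $\HH^1(\langle e_1,e_2\rangle,\cO)=0$, whence $\cO=\cO^{\langle e_1\rangle}+\cO^{\langle e_2\rangle}$. So the element acts trivially on $\cO$.
\end{proof}

\subsection{The fixed point theorem}

\begin{thm}\label{fixed}
Let $F=P*\langle b\rangle$ be a free group of finite rank, with $P$ of rank at least two. Let $\ov F$ be a saturated completion which is a closed normal subgroup of an affine group scheme $\Pi$. Suppose given:
\begin{itemize}
\item an element $t\in\Pi$ centralizing $P$, such that $tbt^{-1}=cba^{-1}$ with $a,c\in P$;
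\item an automorphism $\varphi$ of $\Pi_\Omega$ with $\varphi(\ov F)=\ov F$ and $\varphi(t)=vt$, where $v\in\ov F$;
\item an element $w\in\ov F$ commuting with $\varphi(t)$;
\item a homomorphism $h=(h_1,h_2):\Pi\to\Ga^2$ with $h(v)=0$, $h(c)=(1,0)$ and $h(w)=(0,1)$.
\end{itemize}
Then $w$ fixes exactly one coset $g\ov P$ in $\ov F/\ov P$, and $\varphi(t)=gtg^{-1}$.
\end{thm}

\begin{proof}
Here the sequence \eqref{mv} reads
\[
0\to\Omega\to\cO^P\xrightarrow{\ d\ }\cO\to0,\qquad df(u)=f(ub)-f(u).
\]
Consider the following automorphisms of the scheme $\ov F_\Omega$:
\[
\theta(u)=vtut^{-1},\qquad\theta'(u)=\theta(u)c,\qquad\lambda(u)=wu .
\]
They are restrictions of two-sided translations of $\Pi$, so they act locally finitely on $\cO$. The map $\lambda$ commutes with $\theta$ and $\theta'$. The maps $\theta$ and $\lambda$ commute with right translation by $P$. For $f\in\cO^P$ we have $d(f\circ\lambda)=df\circ\lambda$ and
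\[
d(f\circ\theta)(u)=f(\theta(u)cba^{-1})-f(\theta(u))=f(\theta(u)cb)-f(\theta(u)c)=df(\theta'(u)).
\]
So the sequence is equivariant for $\Z^2$, acting by $(\theta,\lambda)$ on $\cO^P$ and by $(\theta',\lambda)$ on $\cO$.

\smallskip
\emph{An invariant linear form.} We have
\[
h_1\circ\theta'=h_1+1,\qquad h_2\circ\theta'=h_2,\qquad h_2\circ\lambda=h_2+1 .
\]
By Lemma \ref{shift}, the operators $\theta'-1$ and $\lambda-1$ are surjective on $\cO$, and $\lambda-1$ is surjective on the subalgebra $\ker(\theta'-1)$. The Koszul complex gives $\HH_0(\Z^2,\cO)=\HH_1(\Z^2,\cO)=0$. Hence $\Omega\to\HH_0(\Z^2,\cO^P)$ is an isomorphism. In other words, there is an invariant linear form $\mu$ on $\cO^P$ with $\mu(1)=1$.

\smallskip
\emph{This form is a vertex.} The bilinear form $\mu(ff')-\mu(f)\mu(f')$ vanishes when $f$ or $f'$ is constant. It therefore descends to a linear form on $\cO\otimes\cO$, invariant under $\theta'\otimes\theta'$. By Lemma \ref{shift}, applied with $h_1\otimes1$, this form is zero. So $\mu$ is multiplicative. By Proposition \ref{tree}(2), it is evaluation at a coset $g\ov P$ fixed by $\theta$ and $\lambda$.

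The difference of the evaluations at two cosets fixed by $\theta$ descends to a $\theta'$-invariant form on $\cO$, so it vanishes. Thus $g\ov P$ is the only coset fixed by $\theta$. In the same way, it is the only coset fixed by $\lambda$.

\smallskip
\emph{Conclusion.} Put $\psi=\mathrm{Ad}(g^{-1})\circ\varphi$. From $\theta(g)\in g\ov P$ we get $\psi(t)=qt$ with $q\in\ov P$. Every element of $\varphi(\ov P)$ commutes with $vt$. Its left translation thus commutes with $\theta$ and fixes $g\ov P$. This means that $\psi(\ov P)\subset\ov P$. Now $\psi(\ov P)$ commutes with both $qt$ and $t$, hence with $q$. So $\psi^{-1}(q)\in\ov F$ centralizes $P$, and $q=1$ by Corollary \ref{center}.
\end{proof}

\section{Configuration spaces}\label{conf}

We apply Theorem \ref{fixed} to the fibers of the projections between configuration spaces. From here until Subsection \ref{proofmain}, $X$ is a curve of genus at least two, and $X_n$ is the variety of $n$ distinct ordered points on $X$. Put $\Gamma_n=\pi_1(X_n(\CC))$.

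We treat two settings together. In the \textbf{full setting} we use the class $\ML(X_n)$, and in the \textbf{unipotent setting} we use the unipotent class. In either case the groups of the class are denoted by $\Pi_n\subset G_n$, and flat lifts on $X_n$ refer to this class. Note that $G_0=G$. By (M2) and (M3), $\Pi_n$ is a completion of $\Gamma_n$.

\subsection{The fiber groups}

Forgetting the last point is a fibration $p:X_{n+1}\to X_n$ of aspherical spaces. Let $F_{n+1}$ be the kernel of $\Gamma_{n+1}\to\Gamma_n$. It is the fundamental group of the fiber $X(\CC)\setminus\{x_1,\dots,x_n\}$.

The group $\Gamma_{n+1}$ fixes the classes of the punctures in $\HH_1(F_{n+1})$ and acts trivially on the quotient by them. So it acts unipotently on $\HH_1(F_{n+1})$. By dévissage, the direct images used below preserve unipotence.

\begin{prop}\label{fiber}
For $n\geq0$, the closure $\ov F_{n+1}$ in $\Pi_{n+1}$ is the kernel of the surjection $G_{n+1}\to G_n$. It is a saturated completion of $F_{n+1}$.
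\end{prop}

\begin{proof}
Write $F=F_{n+1}$. The kernel lies in $\Pi_{n+1}$ and contains $\ov F$. A finite-dimensional representation of $\Pi_{n+1}/\ov F$ embeds in some object $L$ of our class, hence in $L^F=p^*R^0p_*L$. The kernel acts trivially on the latter. This proves the first assertion.

Let $M$ be a finite-dimensional representation of $\ov F$ and $\xi\in\HH^1(F,M)$. We have to kill $\xi$ by enlarging $M$.

Suppose first that $n\geq1$, and let $z\in F$ be the loop around $x_n$. Let $I$ be the augmentation ideal of $\Q[F]$. The conjugation action of $\Gamma_{n+1}$ on $\Q[F]/I^r$ is unipotent, so it extends to $\Pi_{n+1}$. Since $F$ is free and nonabelian, $z$ acts nontrivially for large $r$. By \eqref{cyclic}, we may therefore enlarge $M$ until $\xi$ restricts to zero on $\langle z\rangle$. For any $n$, we may then assume by Lemma \ref{obs} and \eqref{cofree} that $M$ is an object $L$ of our class.

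We define a family of curves $p^+:X_{n+1}^+\to X_n$, a section $e$, and a motivic sheaf $L^+$ on $X_{n+1}^+$.
\begin{itemize}
\item If $n=0$, take $X_1^+=X$ and $L^+=L$, and let $e$ be any $k$-point.
\item If $n\geq1$, obtain $X_{n+1}^+$ from $X_{n+1}$ by adding the section $e=\{x_{n+1}=x_n\}$, and let $L^+$ be the extension of $L$ by zero.
\end{itemize}
In both cases $\xi$ is the restriction of a class $\xi^+$ in the first cohomology of $L^+$ on the fiber of $p^+$. On $X_{n+1}$, form the cone
\[
C=\mathrm{cone}\big(p^*Rp^+_*L^+\longrightarrow L\oplus p^*e^*L^+\big).
\]
Its cohomology sheaves belong to our class. A section of $L^+$ over a fiber is zero as soon as it vanishes at $e$. Hence $C$ lies in nonnegative degrees, and $L\to\mathcal H^0C$ is injective.

On the fiber of $p$, the class $\xi^+$ defines a morphism from $\Q[-1]$ to the constant complex $p^*Rp_*^+L^+$. Its composite with the displayed arrow is $(\xi,0)$. So $\xi$ dies in $\HH^1(F,C)$, which contains $\HH^1(F,\mathcal H^0C)$. Thus $L\subset\mathcal H^0C$ kills $\xi$.
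\end{proof}

\subsection{Extension of flat lifts}

\begin{thm}\label{cusp}
In either setting, if $\sigma\in G$ has a flat lift on $X$, then it has a flat lift on $X_n$ for every $n\geq1$.
\end{thm}

\begin{proof}
Suppose that $\sigma$ has a flat lift $\tau_n$ on $X_n$. Choose a basepoint $(x_1,\dots,x_{n-1},y,y')$ of $X_{n+1}$ and put $Y=X(\CC)\setminus\{x_1,\dots,x_{n-1}\}$. Let $p$ forget $y'$ and let $p'$ forget $y$. Their fiber groups are
\[
F=\pi_1(Y\setminus\{y\},y'),\qquad F'=\pi_1(Y\setminus\{y'\},y).
\]
Put $N=\ov F\cap\ov{F'}$ and $\pi=\pi_1(Y,y')$. By Proposition \ref{fiber}, $\ov\pi=p'_*(\ov F)$ is the kernel of $G_n\to G_{n-1}$, and it is saturated.

\smallskip
\emph{Step 1: normalized automorphisms.} Choose $\tau\in G_{n+1}$ with $p_*\tau=\tau_n$. The elements $p'_*\tau$ and $\tau_n$ have the same image in $G_{n-1}$. After multiplying $\tau$ by an element of $\ov F$, we therefore have $p_*\tau=p'_*\tau=\tau_n$. Call an automorphism $\varphi$ of $\Pi_{n+1,\Omega}$ \emph{normalized} if it is conjugation by such a $\tau$. Then
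\[
\varphi(\gamma)\in N\gamma\qquad\text{for all }\gamma\in\Pi_{n+1}.
\]
Composing with conjugation by an element of $N$ preserves normalization. We will find a normalized automorphism which is the identity.

\smallskip
\emph{Step 2: pairs of loops.} Call $(\alpha,\beta)\in F'\times F$ a \emph{good pair} if $\alpha$ and $\beta$ are represented by disjoint simple loops whose union does not separate $Y$. Then $\alpha$ and $\beta$ commute in $\Gamma_{n+1}$, and their classes in $\HH_1(X(\CC),\Q)$ are linearly independent.

Let $P_\alpha=\pi_1(Y\setminus\alpha,y')$. We have $F=P_\alpha*\langle b\rangle$, where $b$ crosses $\alpha$ once. Conjugation by $\alpha$ acts on $F$ by pushing the puncture $y$ along $\alpha$. This is a product of opposite Dehn twists on the two sides of $\alpha$ \cite[Section 4.2]{FM}. So it fixes $P_\alpha$ and sends $b$ to $cba^{-1}$, where $a,c\in P_\alpha$ are parallel to $\alpha^{\pm1}$.

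Project $X_{n+1}$ to its last coordinate and use the independence of the two homology classes. This gives $h:\Pi_{n+1}\to\Ga^2$ which vanishes on $\ov{F'}$ and satisfies $h(c)=(1,0)$ and $h(\beta)=(0,1)$. For normalized $\varphi$, Theorem \ref{fixed} applies with $t=\alpha$ and $w=\varphi(\beta)$. It gives
\begin{equation}\label{conj}
\varphi(\alpha)=g\alpha g^{-1},\quad\text{where }g\ov P_\alpha\in\ov F/\ov P_\alpha\text{ is the only coset fixed by }\varphi(\beta).
\end{equation}
If $\varphi(\beta)=\beta$, this coset is $\ov P_\alpha$, and so $\varphi(\alpha)=\alpha$. The situation is symmetric in $y$ and $y'$. Hence, for every good pair,
\begin{equation}\label{iff}
\varphi(\alpha)=\alpha\iff\varphi(\beta)=\beta .
\end{equation}

\smallskip
\emph{Step 3: fixing one loop.} Apply $p'_*$ to the coset in \eqref{conj}. Since $p'_*\varphi(\beta)=\beta$, the coset of $p'_*(g)$ in $\ov\pi/p'_*(\ov P_\alpha)$ is fixed by $\beta$. Now $\pi$ is an HNN extension of $P_\alpha$ over $\langle c\rangle$, and $h_2(c)=0$ while $h_2(\beta)=1$. By Proposition \ref{tree}(3), this coset is the trivial one.

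We can thus multiply $g$ on the right by an element of $\ov P_\alpha$ to arrange that $p'_*(g)=1$, that is, $g\in N$. Then $\mathrm{Ad}(g^{-1})\circ\varphi$ is normalized and fixes $\alpha$.

\smallskip
\emph{Step 4: fixing all loops.} Since the genus is at least two, we can choose simple loops $\alpha_1,\alpha_2$ which meet only at $y$, transversally, and a loop $\beta_0$ which forms a good pair with each of them. By Step 3, some normalized $\varphi$ fixes $\alpha_1$. By \eqref{iff}, it fixes $\beta_0$, then $\alpha_2$, and then every $\beta$ forming a good pair with $\alpha_1$ or $\alpha_2$.

The surface $Y\setminus\alpha_i$ has positive genus, so $P_{\alpha_i}$ is generated by nonseparating simple loops. Hence $\varphi$ fixes $P_{\alpha_1}$ and $P_{\alpha_2}$ pointwise. These two groups generate $F$ by van Kampen's theorem: the open sets $Y\setminus\alpha_i$ cover $Y\setminus\{y\}$ and have connected intersection. So $\varphi$ is the identity on $\ov F$.

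For $\gamma\in\Pi_{n+1}$, the element $\gamma^{-1}\varphi(\gamma)$ then lies in $\ov F$ and centralizes $\ov F$. It is trivial by Corollary \ref{center}.
\end{proof}

\section{Tangential basepoints along the small diagonal}\label{diag}

We now let the $n$ points collide. We show that a flat lift on $X_n$ specializes to the configuration space of the affine line, and that the class so obtained is large enough to compute the cohomology of all its finite covers. The main theorems follow.

\subsection{The completed braid group}

Fix $x\in X(k)$ and an identification $\mathrm T_xX\simeq\mathbb A^1$. Let $A_n$ be the configuration space of $n$ points on $\mathbb A^1$. The deformation to the normal cone of $x$ is a smooth family of curves over $\mathbb A^1$. It is $X\times\Gm$ away from $0$, and its fiber at $0$ is $\mathrm T_xX$. Applying Lemma \ref{spec} to its relative configuration space gives an exact tensor functor
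\[
\ML(X_n)\to\ML(A_n).
\]
Its realization is restriction to configurations in a small disc $D$ around $x$.

Let $\cT_n$ be the class on $A_n$ generated by the image of our class on $X_n$. Then $G_{\cT_n}$ is a closed subgroup of $G_n$, and $\Pi_{\cT_n}$ is the closure $\ov B_n\subset\Pi_n$ of the pure braid group $B_n=\pi_1(A_n(\CC))$. The kernel of $G(A_n)\to G_n$ lies in $\Pi(A_n)$. Hence a motivic local system on $A_n$ belongs to $\cT_n$ if and only if its monodromy extends to $\ov B_n$.

Take all basepoints in $D$. For $m\geq2$, put
\[
E_m=\ker(B_m\to B_{m-1})=\pi_1(D\setminus\{x_1,\dots,x_{m-1}\})\subset F_m .
\]

\begin{lem}\label{normalizer}
The completion $\ov E_m$ is saturated, and it is its own normalizer in $\ov F_m$.
\end{lem}

\begin{proof}
The group $F_m$ is the amalgam of $E_m$ and $\pi_1(X(\CC)\setminus D)$ along the boundary of $D$. So $\ov E_m$ is saturated by Proposition \ref{tree}(1). If $m\geq3$, the intersection number with an arc in $D$ from $x_1$ to $x_2$ vanishes on the boundary but not on $E_m$. Proposition \ref{tree}(3) then gives the second assertion.

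Let $m=2$, so that $E_2=\langle z\rangle$ with $z$ the loop around $x_1$. In the unipotent setting, $\ov F_2$ is a free prounipotent group, and a nontrivial one-parameter subgroup of such a group is its own normalizer.

In the full setting, choose a connected Galois étale cover of $X$ of degree at least three. Let $K\subset F_2$ be the corresponding normal subgroup, which contains $z$. Then $\ov F_2/\ov K=F_2/K$, and $\ov K$ is saturated by Shapiro's lemma. The group $F_2/K$ permutes simply transitively the classes in $\HH_1(K,\Q)$ of the loops around the points above $x_1$. As there are at least three such points, these classes are pairwise non-proportional. An element normalizing $\ov{\langle z\rangle}$ preserves the line spanned by $z$, so it lies in $\ov K$. But $z$ belongs to a basis of $K$, and Proposition \ref{tree}(3) applies in $\ov K$.
\end{proof}

The group $\ov B_m\cap\ov F_m$ normalizes $\ov E_m$, so the lemma gives an exact sequence
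\begin{equation}\label{braid}
1\to\ov E_m\to\ov B_m\to\ov B_{m-1}\to1 .
\end{equation}

\begin{prop}\label{bubble}
\begin{enumerate}
\item We have $\HH^i(B_n,\cO(\ov B_n))=0$ for $i>0$.
\item In the full setting, every finite quotient of $B_n$ is a quotient of $\ov B_n$.
\item If $\sigma$ has a flat lift on $X$, then it has a flat lift to $\cT_n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{braid}, $\HH^0(E_n,\cO(\ov B_n))=\cO(\ov B_{n-1})$. The representation $\cO(\ov B_n)$ is injective over the normal subgroup $\ov E_n$. As $\ov E_n$ is saturated and $E_n$ is free, the higher cohomology of $E_n$ with these coefficients vanishes. We conclude by the Hochschild--Serre spectral sequence and induction, starting from $B_1=1$.

(2) The map $\widehat E_m\to\widehat F_m$ is injective, by M.~Hall's theorem on finitely generated subgroups of free groups. The map $\widehat F_m\to\widehat\Gamma_m$ is injective as well. By induction, $\widehat B_n\to\widehat\Gamma_n$ is injective. Every finite quotient of $B_n$ therefore factors through the image of $B_n$ in some finite quotient of $\Gamma_n$. This image is a quotient of $\ov B_n$.

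(3) Let $\tau\in G_n$ be a flat lift, as given by Theorem \ref{cusp}. Let $\sigma_0\in G_{\cT_n}$ be any element above $\sigma$. Then $\tau\sigma_0^{-1}\in\Pi_n$ normalizes $\ov B_n$.

Moving the whole disc $D$ along framed loops of $X$ gives a subgroup of $\Gamma_n$ which centralizes $B_n$ and surjects onto $\Gamma_1$. Choose $\kappa$ in its closure such that $g=\kappa^{-1}\tau\sigma_0^{-1}$ has trivial image in $\Pi_1$. The element $g$ still normalizes $\ov B_n$.

We show by induction on $m$ that the image $g_m$ of $g$ in $\Pi_m$ lies in $\ov B_m$. If this holds for $m-1$, then $g_m=bu$ with $b\in\ov B_m$ and $u\in\ov F_m$. The element $u$ normalizes $\ov B_m\cap\ov F_m=\ov E_m$, so $u\in\ov E_m$ by Lemma \ref{normalizer}.

Thus $g\in\ov B_n$. The element $\kappa^{-1}\tau=g\sigma_0$ lies in $G_{\cT_n}$ and centralizes $\ov B_n$.
\end{proof}

\subsection{Proof of the main theorem}\label{proofmain}

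Let now $X$ be any hyperbolic curve. In this subsection, $\sigma\in G$ is an element which acts on $\Pi(X,\bx)$ by an inner automorphism. By Lemma \ref{covers}, $\sigma$ has a flat lift on every connected finite étale cover of $X$. Some such cover has genus at least two. We may therefore assume that $X$ has genus at least two, and we work in the full setting.

For $n\geq3$, the map $q:A_n\to\cM_{0,n+1}$ is a trivial fibration with fiber $\Gm\times\mathbb A^1$. Let $\cT'_n$ be the class of those $L$ on $\cM_{0,n+1}$ with $q^*L\in\cT_n$. By Proposition \ref{bubble}(1) and (2), it contains every motivic local system whose realization is an iterated extension of local systems with finite monodromy. By Proposition \ref{bubble}(3), $\sigma$ has a flat lift $\tau$ to $\cT_n$, and this induces one to $\cT'_n$.

\begin{thm}\label{hurwitz}
The element $\sigma$ acts trivially on $\HH^i(Z)$, for every finite étale cover $f:Z\to\cM_{0,n+1}$.
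\end{thm}

\begin{proof}
By Lemma \ref{covers} on $\cM_{0,n+1}$, the lift $\tau$ acts trivially on $q^*f_*\Q$. By Lemma \ref{coh} and Proposition \ref{bubble}(1), $\sigma$ acts trivially on $\HH^i(A_n,q^*f_*\Q)$. This motive contains $\HH^i(Z)$.
\end{proof}

\begin{thm}\label{paths}
Let $W$ be a smooth connected variety over $\Qb$, with ordinary or tangential basepoints $\mathbf a,\mathbf b$ over $\Qb$. Then $\sigma$ acts trivially on $\HH^0(\Pm{\mathbf a}{\mathbf b}W)$.
\end{thm}

\begin{proof}
By Theorem \ref{hurwitz}, $\sigma$ acts trivially on $\Q(-1)\subset\HH^1(\cM_{0,4})$.

Suppose first that the basepoints are ordinary points $a,b$. By the theorems of Bertini and Lefschetz, there is a smooth connected affine curve $C\to W$ over $\Qb$ which passes through $a$ and $b$ and induces a surjection on $\HH_1$ with rational coefficients. It induces a surjection on unipotent torsors of paths, so we may replace $W$ by $C$.

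By Belyi's theorem, there are a dense open subset $V\subset C\setminus\{a,b\}$ and a finite étale map $f:V\to\cM_{0,4}$. The functor $f_*$ sends the unipotent class on $V$ into $\cT'_3$. By Lemma \ref{covers}, $\sigma$ has a flat lift $\tau'$ to this class. Lemma \ref{coh} applies to it, because $\pi_1(V(\CC))$ is free and its unipotent completion is saturated.

Let $L$ belong to the unipotent class on $C$. The automorphism $\tau'$ of $L|_V\otimes\Omega$ extends to $C$. For $s\in\{a,b\}$, the residue is a morphism of motives
\[
\HH^1(V,L)\to L_s(-1),
\]
and it is surjective because $V\cup\{s\}$ is affine. Hence $\sigma$ and $\tau'$ have the same action on $L_s$.

Apply this to the ind-object $\mathcal P_a$. On its fiber at $a$, the common action commutes with monodromy and preserves $\epsilon$. Since $f(\gamma)=\epsilon(\gamma f)$, it is the identity. So $\tau'$ is the identity on the local system $\mathcal P_a$, and $\sigma$ is the identity on its fiber at $b$.

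For a tangential basepoint $\mathbf a$ we argue as in \cite[Section 4]{DG}. By the groupoid structure of \cite{TD}, it suffices to find one path from an ordinary point to $\mathbf a$ which is fixed by $\sigma$. By functoriality, we may replace $W$ by a curve with tangent vector $\mathbf a$. We shrink this curve so that a local parameter at $\mathbf a$ defines a map to $\Gm$.

Let $\gamma$ be such a path and $z$ the local monodromy at $\mathbf a$. The augmentation defining $\mathbf a$ factors through the motive of the logarithmic point \cite{TD}. So $z$ spans a copy of $\Q(1)$ and is fixed by $\sigma$. The loop $\gamma z\gamma^{-1}$ is based at an ordinary point, so it is fixed too. Writing $\sigma\gamma=\gamma u$, we see that $u$ commutes with $z$. In a free prounipotent group this forces $u=z^\lambda$ for some $\lambda\in\Omega$. On $\Gm$, the augmentation at a tangent vector $v$ at $0$ is the augmentation at the ordinary point $v$. The image of $\gamma$ in $\Gm$ is therefore fixed, and $\lambda=0$.
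\end{proof}

\begin{cor}\label{examples}
The element $\sigma$ acts trivially on the motives of abelian varieties, on $1$-motives and on mixed Tate motives over number fields.
\end{cor}

\begin{proof}
The motive $\HH^0(\Pm abW)$ contains $\HH^1(W,\{a,b\})$. Taking $W$ to be a semiabelian variety gives the first two cases.

By \cite[Corollary B]{KRS}, the class of every framed mixed Tate motive over a number field is a linear combination of motivic multiple polylogarithms. These are matrix coefficients of the torsors of paths of \cite{DG} on punctured lines. The element $\sigma$ acts trivially on $\Q(1)$ and on these torsors, since the end of the preceding proof applies equally to the tangential basepoints of \cite{DG}. This gives the third case.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{The unipotent fundamental group}\label{unip}

\begin{proof}[Proof of Theorem \ref{mainun}]
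Let $\sigma\in G$ act trivially on $\HH^0(\Pm xxX)$. By Subsection \ref{pathsub}, it has a flat lift to the unipotent class on $X$. By Proposition \ref{bubble} in the unipotent setting, it has a flat lift to $\cT_3$, and $\ov B_3$ is saturated. So $\cT_3$ is the whole unipotent class on $A_3$. It follows that $\sigma$ acts on $\pi_1^\un(\cM_{0,4})$ by an inner automorphism, at ordinary basepoints and hence at the standard tangential basepoint at $0$. In particular, $\sigma$ acts trivially on $\Q(1)$.

Let $\gamma$ be the straight path between the standard tangential basepoints at $0$ and $1$, and write $\sigma\gamma=u\gamma$. Let $z_0,z_1$ be the associated free generators. Then $\sigma z_0=z_0$ and $\sigma z_1=uz_1u^{-1}$. If this automorphism is conjugation by $g$, then $g$ centralizes $z_0$ and $g^{-1}u$ centralizes $z_1$. Hence $u=z_0^\lambda z_1^\mu$ with $\lambda,\mu\in\Omega$. The abelianized torsor of paths is given by the Kummer classes of $\pm1$, which vanish rationally. So $\lambda=\mu=0$.

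Thus $\sigma$ acts trivially on the torsor of paths from $0$ to $1$. By Brown's theorem \cite{Br}, this torsor generates the mixed Tate motives over $\Z$. This proves the first assertion.

The Hodge realization of mixed Tate motives over $\Z$ is fully faithful, and its image is stable under subobjects \cite[Proposition 2.14]{DG}. This gives the assertion on Mumford--Tate groups. Finally, the periods of a subquotient of a tensor construction lie in the field generated by the periods of the original motive. Multiple zeta values are periods of mixed Tate motives over $\Z$, which gives the last assertion.
\end{proof}

\end{document}
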